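\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{eg}[thm]{Example}
\newtheorem{thmintro}{Theorem}
\renewcommand*{\thethmintro}{\Alph{thmintro}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\OI}{\mathcal{O}_\infty}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ca}{$C^*$-algebra}

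\title{A Rokhlin lemma for flows on nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which flows on a separable nuclear $C^*$-algebra have the Rokhlin property after tensoring with the trivial flow on $\OI$. They are exactly the flows for which every ideal in the crossed product by every closed subgroup of $\R$ is induced. The algebra need not be simple or unital, and the flow need not have an invariant state. It follows that these flows are classified, after tensoring with $\mathcal{O}_2\otimes\K$, by the flow on the primitive ideal space, and after tensoring with $\OI\otimes\K$, by this flow together with ideal-related $KK$-theory.

The main new tool is a theorem that produces invariant states for bounded perturbations of an arbitrary flow on an arbitrary factor. It allows us to use the resonance phenomenon of Houdayer and Marrakchi in the absence of a trace.
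\end{abstract}

\maketitle

\section*{Introduction}

In ergodic theory, the Rokhlin lemma passes from a qualitative hypothesis, freeness, to the existence of tall towers. For actions of continuous groups on \ca s, the towers are usually assumed from the outset. This is the case in Gardella's classification of circle actions with the continuous Rokhlin property \cite{Gar}, in its extension by Arano and Kubota \cite{AK}, and in Szab\'o's classification of Rokhlin flows \cite{Sza}. The dynamical Kirchberg--Phillips theorem of Gabe and Szab\'o \cite{GS} rests on a related assumption, isometric shift-absorption. To apply these results one needs the lemma itself, that is, a form of freeness which produces the towers.

For automorphisms of Kirchberg algebras, aperiodicity suffices \cite{Nak}. For compact groups acting on Kirchberg algebras, isometric shift-absorption was characterized by Mukohara \cite{Muk} and Izumi \cite{Izu}. The Rokhlin property is then a different matter, because it restricts $K$-theory: for instance, a circle action with the continuous Rokhlin property forces $K_0(A)\cong K_1(A)$; see \cite{Gar}. For flows, the Rokhlin property was introduced by Kishimoto \cite{Kis96} and verified for particular families, such as quasi-free flows on Cuntz algebras \cite{Kis02,BKR}. Szab\'o asks in the introduction of \cite{Sza} when it holds automatically. The corresponding question for the hyperfinite II$_1$-factor was recently settled by Houdayer and Marrakchi \cite{HM}.

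In this paper we answer the question for all separable nuclear \ca s, up to tensoring with $\OI$. Let us call a flow $\alpha$ on $A$ \emph{residually free} if, for every closed subgroup $G\subseteq\R$, every ideal of $A\rtimes_\alpha G$ is induced from an invariant ideal of $A$. For $A=C_0(X)$, this says that the flow on $X$ is free. For simple $A$, it says that $\alpha_t$ is outer for $t\neq0$ and that $A\rtimes_\alpha\R$ is simple.

\begin{thmintro}(See Theorem~\ref{thm:main}).
Let $\alpha$ be a flow on a separable nuclear \ca\ $A$. Then the following are equivalent:
\begin{enumerate}
\item $\alpha$ is residually free;
\item for every flow $\gamma$ on a \ca\ $D$, all ideals of $(A\otimes D)\rtimes_{\alpha\otimes\gamma}\R$ are induced;
\item $\alpha\otimes\id_{\OI}$ has the Rokhlin property.
\end{enumerate}
\end{thmintro}

We stress that $\Prim(A)$, and the flow on it, are arbitrary. Together with \cite{Sza} and Kirchberg's classification of non-simple algebras, Theorem~A gives a classification in which both the hypothesis and the invariant are expressed through ideals.

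\begin{thmintro}(See Corollary~\ref{cor:class}).
Let $\alpha$ and $\beta$ be residually free flows on separable nuclear \ca s $A$ and $B$. Then $\alpha\otimes\id_{\mathcal{O}_2\otimes\K}$ and $\beta\otimes\id_{\mathcal{O}_2\otimes\K}$ are cocycle conjugate if and only if the flows on $\Prim(A)$ and $\Prim(B)$ are conjugate. The same holds for $\OI\otimes\K$, provided that the conjugacy is required to underlie an ideal-related $KK$-equivalence.
\end{thmintro}

One ingredient of the proof is the resonance phenomenon discovered in \cite{HM}, which concerns the dual action on the bicentralizer; see \cite{AHHM} for the origin of this action. Section~1 contains a self-contained proof of the version that we need, for ergodic state-preserving flows. The idea is due to Houdayer and Marrakchi, and it depends on having an invariant state. If $A$ is unital and simple, such a state exists and sees all of $A$. In general there may be none, or all of them may vanish on the ideal under consideration. We overcome this with the following result. For a flow on a von Neumann algebra $M$, we write $M^c$ for the \ca\ of elements with norm-continuous orbit.

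\begin{thmintro}(See Theorem~\ref{thm:states}).
Let $\sigma$ be a flow on a factor $M_0$, let $e\in M_0^c$ be nonzero, and give $M=M_0\otimes\B(\ell^2)$ the flow $\sigma\otimes\id$. Then some bounded perturbation of this flow has an invariant state on $M^c$ whose restriction to the ideal generated by $e\otimes1$ has norm at least $3/4$.
\end{thmintro}

Theorem~C is proved in Section~2, by a quantitative version of Connes' technique of passing to corners with small spectrum \cite{Con}. Our corners are only approximately invariant, and the point is that a wide spectral gap allows one to slow them down by a small perturbation. Section~3 combines the two ingredients, and Section~4 contains the proofs of Theorems~A and~B.

Our methods do not remove the tensor factor $\OI$. In particular, we do not know whether a residually free flow must itself have the Rokhlin property when both $A$ and $A\rtimes_\alpha\R$ are Kirchberg algebras.

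\vspace{0.3cm}

\textbf{Notation and terminology.}
The generator of a flow $\sigma$ on $M$ is denoted by $\delta$. For $k=k^*\in M$, the flow generated by $\delta^k=\delta+i[k,\cdot\,]$ is denoted by $\sigma^k$. It satisfies $\|\sigma^k_t-\sigma_t\|\leq2|t|\|k\|$.

We write $M(I)$ for the Arveson spectral subspace of a closed set $I$, so that $x\in M(\{p\})$ means $\sigma_t(x)=e^{ipt}x$. Spectra add under multiplication and change sign under adjoints, and $\|\delta(x)\|\leq P\|x\|$ for $x\in M([-P,P])$. For $g\in C_c^\infty(\R)$, written as $g(p)=\int\check g(t)e^{ipt}dt$, we set $\Pi_g(x)=\int\check g(t)\sigma_t(x)\,dt$. The bound $\|\Pi_g\|\leq\|\check g\|_1$ is unchanged when $g$ is translated or dilated. For $f\in C_c^\infty(\R)$ and $h=h^*$ we have $\|\delta(f(h))\|\leq C_f\|\delta(h)\|$, where $C_f$ scales like $\|f'\|_\infty$ under dilation.

A \emph{column} over $M$ is a finite column matrix $x=(x_j)_j$, and $x^*ax=\sum_jx_j^*ax_j$. A \emph{convex combination} of columns $x^{(i)}$ is the concatenation of the columns $\lambda_i^{1/2}x^{(i)}$, where $\lambda_i\geq0$ and $\sum_i\lambda_i=1$. We use the same term for vectors in $H^{\oplus\infty}$.

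In the standard form \cite{Haa} of a von Neumann algebra, we write $\eta y=Jy^*J\eta$, and $\xi_\omega$ is the vector in the positive cone representing $\omega$. Recall that $\|\xi_\omega-\xi_{\omega'}\|^2\leq\|\omega-\omega'\|$. Every vector $\eta$ equals $v\xi_{\omega_\eta}$, where $v$ is a partial isometry in the algebra and $\omega_\eta(y)=\langle\eta y,\eta\rangle$. Flows are implemented canonically, by $U_t=e^{itT}$. Weak containment of representations is denoted by $\prec$.

\section{Resonance for ergodic flows}

In this section we study the completely positive maps that can be approximated using columns of almost constant frequency. The main result is Theorem~\ref{thm:res}. We begin with a standard way of obtaining columns from vectors.

\begin{lma}\label{lma:columns}
Let $N\subseteq\B(H)$ be a von Neumann algebra, let $\xi\in H$, and let $(\eta_i)_i$ be a net in $H^{\oplus\infty}$ with $\langle b\eta_i,\eta_i\rangle\to\langle b\xi,\xi\rangle$ for all $b\in N'$. Given $i_0$ and $\ep>0$, there are a convex combination $\eta$ of vectors $\eta_i$ with $i\geq i_0$, and a contractive column $x$ over $N$, such that $\|x\xi-\eta\|<\ep$.
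\end{lma}
\begin{proof}
By Mazur's theorem, we can choose $\eta$ so that the functionals on $N'$ given by $\xi$ and $\eta$ are at distance less than $\ep^2$. Their vectors $\xi_+$ and $\eta_+$ in the standard form of $N'$ are then at distance less than $\ep$. There are $N'$-linear partial isometries $v$ and $w$ with $v\xi=\xi_+$ and $w\eta_+=\eta$. The operator $wv$ is an infinite column over $N$, and a truncation of it has the desired property.
\end{proof}

For the rest of this section, $N$ is a von Neumann algebra with a faithful normal state $\varphi$, and $\sigma$ is a $\varphi$-preserving flow with $N^\sigma=\C$. We work in the GNS space $H$, with cyclic vector $\Omega$. By the mean ergodic theorem, the averages of $\sigma_s(a)$ over long intervals converge strongly to $\varphi(a)$. Unital completely positive $\varphi$-preserving maps on $N$ are normal. We regard them also as contractions on $H$, where they form a weakly compact set.

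\begin{df}
For $p\in\R$, let $\cS_p$ be the set of unital completely positive $\varphi$-preserving maps $\Phi\colon N\to N$ for which there is a net $(x_i)_i$ of contractive columns over $N$ satisfying
\begin{enumerate}
\item $x_i^*ax_i\to\Phi(a)$ weakly, for all $a\in N$;
\item $\|(\sigma_t(x_i)-e^{ipt}x_i)\Omega\|\to0$, locally uniformly in $t$.
\end{enumerate}
\end{df}

Fix a free ultrafilter on $\mathbb{N}$, and let $m_s$ denote the limit along it of the averages over $s\in[-n,n]$. For $x,x',a\in N$, set
\[\Gamma_{x',x}(a)=m_s\big(\sigma_s(x')^*a\sigma_s(x)\big).\]

\begin{lma}\label{lma:semigroup}
\begin{enumerate}
\item Each $\cS_p$ is convex, and its elements commute with $\sigma$. The set $\{(p,\Phi)\colon\Phi\in\cS_p\}$ is closed, and $\cS_p\cS_q\subseteq\cS_{p+q}$.
\item If $\|x\Omega\|=1$, then $\Gamma_{x,x}$ is unital, completely positive and $\varphi$-preserving. If the spectral supports of unit vectors $x_n\Omega$ shrink to $\{p\}$, then every cluster point of $(\Gamma_{x_n,x_n})_n$ belongs to $\cS_p$.
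\end{enumerate}
\end{lma}
\begin{proof}
(1) Since $N'\Omega$ is dense, $\sigma_t(x_i)-e^{ipt}x_i$ tends to zero strongly, locally uniformly in $t$. Hence $\Phi$ commutes with $\sigma$. If $(x_i)_i$ and $(y_j)_j$ are nets for $\Phi$ and $\Psi$, then the Kronecker products $y_jx_i$, with the limit over $j$ taken first, give a net for $\Phi\circ\Psi$. The other assertions are clear.

(2) The first assertion follows from the mean ergodic theorem. Consider the vectors $\eta(s)=(2n)^{-1/2}U_sx\Omega$ in $L^2([-n,n],H)\cong H^{\oplus\infty}$. They satisfy
\[\|U_t\eta-e^{ipt}\eta\|=\|U_tx\Omega-e^{ipt}x\Omega\|,\]
and along the ultrafilter we have $\langle ab\eta,\eta\rangle\to\langle\Gamma_{x,x}(a)b\Omega,\Omega\rangle$ for $a\in N$ and $b\in N'$. Thus a cluster point $\Phi$ admits vectors $\eta_i$ with $\|U_t\eta_i-e^{ipt}\eta_i\|\to0$ locally uniformly and $\langle ab\eta_i,\eta_i\rangle\to\langle\Phi(a)b\Omega,\Omega\rangle$. Both conditions pass to convex combinations, so Lemma~\ref{lma:columns} shows that $\Phi\in\cS_p$.
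\end{proof}

\begin{thm}\label{thm:res}
Assume that $N\neq\C$. Then there are an idempotent $E\in\cS_0$ and a subgroup $\Sigma\subseteq\R^2$, which is either a lattice or of the form $\{0\}\times p_0\Z$ with $p_0\neq0$, such that $\sigma_t\circ E\in\cS_p$ for all $(t,p)\in\Sigma$.
\end{thm}
\begin{proof}
The set $\cS_0$ is a compact convex semigroup of contractions. By the Alaoglu--Birkhoff theorem, it contains the orthogonal projection $E$ onto the space $H_0$ of its common fixed vectors.

The spectrum of $T$ is the Arveson spectrum of $\sigma$, so it is symmetric. Let $\Lambda\neq\{0\}$ be the closed subgroup that it generates. Lemma~\ref{lma:semigroup} shows that $\cS_p\neq\emptyset$ for all $p\in\Lambda$.

Suppose first that $\Lambda=p_0\Z$. By ergodicity, every eigenoperator is a multiple of a unitary, and $N$ is generated by one unitary $u$ of frequency $p_0$. Then $\Ad(u^n)=\id_N$ belongs to $\cS_{np_0}$, and we may take $\Sigma=\{0\}\times p_0\Z$.

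Now suppose that $\Lambda=\R$. For $\Phi\in\cS_p$ and $\Psi\in\cS_{-p}$, the operators $E\Phi E$ and $E\Psi E$ are mutually inverse contractions on $H_0$. Hence $\beta_p=E\Phi E|_{H_0}$ is a unitary which does not depend on $\Phi$, and $\beta_pE\in\cS_p$. By part~(1) of Lemma~\ref{lma:semigroup}, $\beta$ is a weakly continuous one-parameter group commuting with $U$. Write $\beta_p=e^{ipQ}$.

\textbf{Claim:} \emph{for $x,x'\in N$ and $y,y'\in E(N)$, we have}
\begin{equation}\label{eq:four}
m_s\,\varphi\big(y'^*\sigma_s(x')^*y\sigma_s(x)\big)=\langle e^{iQ\otimes T}(y\Omega\otimes x\Omega),y'\Omega\otimes x'\Omega\rangle.
\end{equation}
Fix $y$ and $y'$. The left-hand side is $\langle\Gamma_{x',x}(y)\Omega,y'\Omega\rangle$, and for $x=x'$ it is bounded by $\|x\Omega\|^2\|y\Omega\|\|y'\Omega\|$. It therefore equals $\langle Kx\Omega,x'\Omega\rangle$ for a bounded operator $K$, which commutes with $U$ because $m_s$ is translation invariant. Set $g(p)=\langle\beta_py\Omega,y'\Omega\rangle$. By part~(2) of Lemma~\ref{lma:semigroup}, for each $p$ the numerical radius of $K-g(T)$ on the spectral subspace of $(p-\ep,p+\ep)$ tends to zero with $\ep$. Since $K-g(T)$ commutes with the spectral projections of $T$, it vanishes. This proves the claim.

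Take all four elements in $E(N)$. Since $\varphi$ is invariant and $m_s$ is symmetric, the complex conjugate of the left-hand side of \eqref{eq:four} is
\[m_s\,\varphi\big(x^*\sigma_s(y)^*x'\sigma_s(y')\big)=\langle e^{iT\otimes Q}(y'\Omega\otimes x'\Omega),y\Omega\otimes x\Omega\rangle.\]
It follows that $e^{i(Q\otimes T+T\otimes Q)}=1$ on $H_0\otimes H_0$. In terms of the joint spectrum $L\subseteq\R^2$ of $(T,Q)$ on $H_0$, this says that
\begin{equation}\label{eq:res}
\kappa\tau'+\kappa'\tau\in2\pi\Z\quad\text{for all }(\kappa,\tau),(\kappa',\tau')\in L.
\end{equation}
If $Q=0$, take $\Sigma=\{0\}\times\Z$. Otherwise $H_0\neq\C\Omega$, so $T\neq0$ on $H_0$, and $L$ lies in neither coordinate axis. If $L$ spans $\R^2$, then \eqref{eq:res} places it in a lattice. If $L$ spans a line, then \eqref{eq:res} places it in a cyclic group. In both cases there is a lattice $\Sigma$ such that $p\tau-t\kappa\in2\pi\Z$ for all $(t,p)\in\Sigma$ and $(\kappa,\tau)\in L$. For $(t,p)\in\Sigma$ we get $\beta_p=U_t$ on $H_0$, and thus $\sigma_t\circ E=\beta_pE\in\cS_p$.
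\end{proof}

\section{Invariant states for flows on factors}

The goal of this section is Theorem~\ref{thm:states}. Until then, $M$ is any unital \ca\ with a flow $\sigma$, and $C$ and $c$ denote positive absolute constants. We also use a constant $C_0\geq5$, which is fixed in the proof of Lemma~\ref{lma:iterate}.

\begin{df}
Let $P>0$ and $K\geq1$. A \emph{$(P,K)$-gap element} is a positive element $d\in M([-P/K,P/K])$ of norm one such that $\|dyd\|\leq\frac12\|y\|$ for all $y\in M([P,C_0P])$.
\end{df}

The first lemma shows that a gap element can be made to move exponentially slowly.

\begin{lma}\label{lma:slow}
Let $d$ be a $(P,K)$-gap element with $K\geq16$. Set $m=\lfloor K/16\rfloor$ and $b=d^{2m}$. Then:
\begin{enumerate}
\item $\|d^jyd^j\|\leq2^{-j}\|y\|$ for $j\leq2m$ and $y\in M([\frac54P,(C_0-\frac14)P])$;
\item there is $k=k^*\in M$ with $\|k\|\leq C_1P$ and $\|\delta^k(b)\|\leq C_1P2^{-m/4}$, where $C_1$ is an absolute constant, independent of $C_0$.
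\end{enumerate}
\end{lma}
\begin{proof}
Rescale time so that $P=1$. Part~(1) follows by induction, since $d^{j-1}yd^{j-1}$ belongs to $M([1,C_0])$. Taking adjoints gives the same estimate at negative frequencies.

For (2), note that $b\in M([-\frac18,\frac18])$. Set $u_s=e^{isb}$ for $s\geq0$, and write $u_s=1+d^mGd^m$, where $G\in C^*(1,d)$ has norm at most $s$. Fix $g\in C_c^\infty((-3,3))$ which equals $1$ near $[-2,2]$, and set
\[\Delta(y)=\Pi_g(by)-b\,\Pi_g(y).\]
A fixed smooth partition of unity gives $G=G_0+G_1+G_2$, with spectra contained in $\{|p|\leq\frac74\}$, $\{\frac32\leq|p|\leq\frac72\}$ and $\{|p|\geq\frac{13}4\}$, respectively. Adding spectra, we see that $\Delta$ annihilates $1$, $d^mG_0d^m$ and $d^mG_2d^m$. Applying (1) to the positive and negative frequency parts of $G_1$, we get $\|\Delta(u_s)\|\leq Cs2^{-m}$.

The element $w_s=u_s-\Pi_g(u_s)$ satisfies $w_0=0$ and $\frac{d}{ds}w_s=ibw_s-i\Delta(u_s)$. Hence $\|w_s\|\leq Cs^22^{-m}$. Moreover, $\|\delta^2(w_s)\|\leq C(1+s)^2$. The inequality $\|\delta(w)\|^2\leq4\|w\|\|\delta^2(w)\|$ now shows that $\|\delta(w_s)\|\leq C$ for $s\leq S=2^{m/4}$. Since $\|\delta(\Pi_g(u_s))\|\leq C$, there is $C_1$ with $\|\delta(u_s)\|\leq C_1$ for $0\leq s\leq S$. Set
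\[F_s=-iu_s^*\delta(u_s)=\int_0^su_r^*\delta(b)u_r\,dr\quad\text{and}\quad k=\frac1S\int_0^SF_s\,ds.\]
Then $\frac{d}{ds}F_s=u_s^*\delta(b)u_s=\delta(b)+i[F_s,b]$. Averaging over $[0,S]$ gives $\delta^k(b)=F_S/S$, as desired.
\end{proof}

Next, we find gap elements inside sufficiently slow corners that miss an interval of frequencies.

\begin{lma}\label{lma:walk}
There is $\nu$, depending only on $C_0$, with the following property. Let $K\geq5$, let $R>0$, and let $I\subseteq[-10R,10R]$ be a closed interval of length $R$. Let $h,d\in M$ be positive contractions such that
\begin{enumerate}
\item $\|\delta(h)\|\leq RK^{-\nu}$ and $\|\delta(d)\|\leq RK^{-\nu}$;
\item $\|hyd\|\leq\frac12\|y\|$ for all $y\in M(I)$;
\item there is $x\in M$ with $\|x\|=1$, $hx=x=xd$ and $\|\delta(x)\|\leq10R$.
\end{enumerate}
Then there is an $(R/2C_0,K)$-gap element $d'$ with $\|(1-d)d'\|\leq1/K$.
\end{lma}
\begin{proof}
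Assume that $R=1$, set $P=1/2C_0$, and suppose that there is no such $d'$. Let $n$ be an integer depending only on $C_0$, to be chosen below, and set $w=4^{-n}P/2K$. For $0\leq j\leq n$, we construct $x_j\in M([p_j-4^jw,p_j+4^jw])$ of norm one with
\begin{equation}\label{eq:leak}
\|(1-h)x_j\|,\ \|x_j(1-d)\|\leq(C/w)^{j+2}K^{-\nu}.
\end{equation}
We choose $\nu$ so large that the right-hand side is at most $1/K$ for all $j\leq n$ and $K\geq5$.

Since $\|\delta(x)\|\leq10$, a fixed $g\in C_c^\infty(\R)$ satisfies $\|\Pi_g(x)\|\geq\frac12$. A partition of unity splits $\Pi_g(x)$ into at most $C/w$ pieces, each with spectrum in an interval of length $2w$. One of them has norm at least $cw$, and we let $x_0$ be its normalization. Then $|p_0|\leq C$. The estimate \eqref{eq:leak} follows from $\|(1-h)\sigma_t(x)\|\leq|t|\|\delta(h)\|$ and its analogue for $d$.

Suppose that $x_j$ is given, and set $e=x_j^*x_j$. Then $e\in M([-P/K,P/K])$ and $\|(1-d)e\|\leq1/K$, so $e$ is not a gap element. Choose a contraction $y\in M([P,\frac12])$ with $\|eye\|>\frac12$. Splitting $y$ as above, we find $y'\in M([q-w,q+w])$ with
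\[\tfrac P2\leq q\leq\tfrac35,\qquad\|y'\|\leq C\qquad\text{and}\qquad\|ey'e\|\geq cw.\]
Both $x_jy'e$ and $x_jy'^*e$ have norm at least $cw$. The normalization of either one can serve as $x_{j+1}$, with $p_{j+1}=p_j+q$ or $p_{j+1}=p_j-q$, respectively.

We always choose the sign that moves $p_j$ towards the centre of $I$. If $n$ is a sufficiently large multiple of $C_0$, then some $p_j$ is within $\frac3{10}$ of this centre. As $4^jw\leq\frac15$, we have $x_j\in M(I)$. But $\|hx_jd\|\geq1-2/K>\frac12$, which contradicts (2).
\end{proof}

\begin{lma}\label{lma:iterate}
There are $C_0$ and $K_0\geq8$ with the following property. If $d$ is a $(P,K_0)$-gap element, then there are $k=k^*\in M$ and positive elements $d_n$ of norm one such that $\|\delta^k(d_n)\|\to0$ and $\|(1-d)d_n\|\leq\frac18$ for $n\geq2$.
\end{lma}
\begin{proof}
Let $d$ be a $(P,K)$-gap element with $K\geq K_0$, and take $m$, $b$ and $k$ from Lemma~\ref{lma:slow}. We claim that there is a $(P/6,2K)$-gap element $d'$ for $\sigma^k$ with $\|(1-d)d'\|\leq C/K$.

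Set $R=C_0P/3$ and $I=[R,2R]$. Fix a smooth function supported in $[\frac14,\frac34]$ which equals $1$ near $[\frac13,\frac23]$, and let $g$ be its dilate by $C_0P$. If $y$ is a contraction whose $\sigma^k$-spectrum lies in $I$, then $y=\int\check g(t)\sigma^k_t(y)\,dt$. With $\Pi_g$ taken with respect to $\sigma$, it follows that
\[\|y-\Pi_g(y)\|\leq C\|k\|/C_0P\leq CC_1/C_0.\]
Fix $C_0$ so that this is at most $\frac1{16}$. By part~(1) of Lemma~\ref{lma:slow}, we get $\|byb\|\leq\frac18$ if $K_0$ is large.

Let $f\colon[0,1]\to[0,1]$ be smooth, with $f=0$ on $[0,\frac12]$ and $f=1$ on $[\frac34,1]$. Then $\|f(b)yf(b)\|\leq\frac12$ for $y$ as above. We apply Lemma~\ref{lma:walk} to $\sigma^k$ and $2K$, with both positive contractions equal to $f(b)$, and with $x$ a smooth function of $b$ supported in $[\frac34,1]$. Its hypotheses hold for large $K_0$, because $2^{-m/4}$ decays faster than any power of $K$. We obtain $d'$ with $\|(1-f(b))d'\|\leq1/2K$. Since $\|(1-d)f(b)\|\leq1/m$, the claim follows.

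Starting with $d_1=d$ and iterating, we obtain self-adjoint elements $k_n$ with $\|k_n\|\leq C_1P6^{1-n}$, and $(6^{1-n}P,2^{n-1}K_0)$-gap elements $d_n$ for the perturbation of $\sigma$ by $k_1+\dots+k_{n-1}$. With $k=\sum_nk_n$, we have $\|\delta^k(d_n)\|\to0$. Finally,
\[\|(1-d_1)d_{n+1}\|\leq\|(1-d_1)d_n\|+\|(1-d_n)d_{n+1}\|,\]
so $\|(1-d)d_n\|\leq2C/K_0$ for $n\geq2$. This is at most $\frac18$ if $K_0$ is large.
\end{proof}

\begin{nota}
Given positive contractions $h,d\in M$ and $r\in(0,1)$, let $X_r$ be the space of those $x$ in the domain of $\delta$ for which $x=\chi_{[r,1]}(h)\,x\,\chi_{[r,1]}(d)$ in $M^{**}$. Set
\[\mu_{h,d}(r)=\inf\{\|\delta(x)\|\colon x\in X_r,\ \|x\|=1\}\in[0,\infty].\]
This is a non-decreasing function of $r$.
\end{nota}

\begin{prop}\label{prop:hole}
There is a constant $C_2\geq1$ with the following property. Suppose that $\|\delta(h)\|,\|\delta(d)\|\leq1$, that $\mu_{h,d}(\frac12)\geq C_2$, and that $\mu_{h,d}(\frac34)<\infty$. Then there are $k=k^*\in M$, a $\sigma^k$-invariant state $\psi$, and a continuous function $g\colon[0,1]\to[0,1]$ vanishing on $[0,\frac12]$, such that $\psi(g(d))\geq\frac34$.
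\end{prop}
\begin{proof}
Write $\mu=\mu_{h,d}$. Set $r_0=\frac12$ and $r_{j+1}=r_j+\mu(r_j)^{-1/2}$. If $\mu(r_{j+1})>2\mu(r_j)$ for all $j$, and $C_2$ is large, then $r_j\leq\frac34$ for all $j$ while $\mu(r_j)\to\infty$. This is impossible. Hence there is $r\in[\frac12,\frac34]$ such that $\lambda=\mu(r)$ satisfies $\lambda\geq C_2$ and $\mu(r+\lambda^{-1/2})\leq2\lambda$.

Choose a smooth function $g\colon[0,1]\to[0,1]$ which is $0$ on $[0,r]$ and $1$ on $[r+\lambda^{-1/2},1]$, with $\|\delta(g(h))\|,\|\delta(g(d))\|\leq C\lambda^{1/2}$. For a contraction $y\in M([-\lambda/4,\lambda/4])$, we have $g(h)yg(d)\in X_r$, and so
\[\lambda\|g(h)yg(d)\|\leq\|\delta(g(h)yg(d))\|\leq\lambda/4+2C\lambda^{1/2}\leq\lambda/2.\]
There is also $x$ of norm one with $g(h)x=x=xg(d)$ and $\|\delta(x)\|\leq3\lambda$. For large $C_2$, Lemma~\ref{lma:walk} therefore applies to $g(h)$ and $g(d)$, with $R=\lambda/2$ and $K=K_0$. Combining it with Lemma~\ref{lma:iterate}, we obtain $k$ and positive elements $d_n$ of norm one with $\|\delta^k(d_n)\|\to0$ and $\|(1-g(d))d_n\|\leq\frac14$.

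Take states $\psi_n$ with $\psi_n(d_n)=1$, and average $\psi_n\circ\sigma^k_t$ over $[0,S_n]$, where $S_n\to\infty$ and $S_n\|\delta^k(d_n)\|\to0$. Any cluster point $\psi$ of these averages is as required.
\end{proof}

\begin{thm}\label{thm:states}
Let $\sigma$ be a flow on a factor $M_0$, and extend it by the trivial flow to $M=M_0\otimes\B(\ell^2)$. Let $e\in M_0^c\otimes1$ be nonzero. Then there are $k=k^*\in M^c$, an extremal $\sigma^k$-invariant state $\psi$ on $M^c$, and a positive contraction $b$ in the closed ideal of $M^c$ generated by $e$, such that $\psi(b)\geq\frac34$.
\end{thm}
\begin{proof}
By the Krein--Milman theorem, we may ignore extremality. Replacing $e$ by a suitable smooth function of a smooth approximant of $e^*e$, and rescaling time, we may assume that $e\geq0$, $\|e\|=1$ and $\|\delta(e)\|\leq1$. We work in the standard form of $M$. Fix a small $\ep>0$. The constants implied by $O(\cdot)$ below are absolute.

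For a self-adjoint contraction $y\in M$, set $\bar y=\ep^{-1}\int_0^\ep\sigma_t(y)\,dt$. Choose a positive function $h_y$ of $\bar y$, of norm one, which is supported where $\bar y\leq\min\Sp(\bar y)+\ep$. We can arrange that $\|\delta(h_y)\|\leq C_3$, where $C_3\geq1$ depends only on $\ep$. Since $M$ is a factor and smooth elements are weakly dense, $\mu_{h_y,e}(\frac34)$ is finite. If $\mu_{h_y,e}(\frac12)\geq C_2C_3$ for some $y$, then the theorem follows from Proposition~\ref{prop:hole}, applied in $M^c$ after rescaling time. We assume from now on that this is not the case, and prove the theorem with $k=0$.

Fix a smooth function $g\colon[0,1]\to[0,1]$ which vanishes near $0$ and equals $1$ on $[\frac12,1]$. For each $y$ as above, there is $x\in M$ of norm one with $g(e)x=x$ and $\|\delta(x)\|\leq C_2C_3$, whose right support lies under the support of $h_y$. Take a normal state whose value at $x^*x$ is at least $1-\ep^2$, and average it over a time interval of length $\ep^2/2C_2C_3$. The vector $\xi$ of the averaged state is within $O(\ep)$ of both $x^*x\xi$ and $\xi x^*x$. Hence $\eta_y=x\xi/\|x\xi\|$ satisfies
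\[g(e)\eta_y=\eta_y\qquad\text{and}\qquad\omega_{\eta_y}(\bar y)\leq\min\Sp(\bar y)+O(\ep).\]
Moreover, there is $\tau\in(0,1)$, depending only on $\ep$, such that $\|U_t\eta_y-\eta_y\|\leq\ep$ for $|t|\leq\tau$.

Let $\mathcal V$ be the set of unit vectors $\eta$ with $\|(1-g(e))\eta\|\leq C_g\ep$ and $\|U_t\eta-\eta\|\leq\ep$ for $|t|\leq\tau$. Fix isometries $v_n\in1\otimes\B(\ell^2)$ with orthogonal ranges. They are invariant and commute with $e$, so the vectors $\sum_n\lambda_n^{1/2}v_n\eta_n$ show that $\{\omega_\eta\colon\eta\in\mathcal V\}$ is convex.

Let $\omega$ be a normal state with $\|\omega\circ\sigma_t-\omega\|\leq\ep$ for $|t|\leq1$. For $y$ as above we have $\omega_{\eta_y}(\bar y)\leq\omega(y)+O(\ep)$. The left-hand side is an average of the numbers $\omega_{\eta}(y)$ with $\eta=U_{-t}\eta_y$ and $0\leq t\leq\ep$, and these vectors belong to $\mathcal V$. By the Hahn--Banach theorem, there is $\eta\in\mathcal V$ with $\|\omega_\eta-\omega\|=O(\ep)$.

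Write $\eta=v\xi_{\omega_\eta}$, and set $x_\omega=\tau^{-1}\int_0^\tau\sigma_t(v)\,dt$. Then $x_\omega$ is a contraction with $\|\delta(x_\omega)\|\leq2/\tau$ and $\|x_\omega\xi_\omega-\eta\|=O(\ep^{1/2})$. If $\ep$ is small enough, it follows that $\omega(x_\omega^*g(e)x_\omega)\geq\frac34$.

Apply this to normal states $\omega_n$ with $\|\omega_n\circ\sigma_t-\omega_n\|\to0$ locally uniformly, and set $X=\sum_nv_nx_{\omega_n}v_n^*\in M^c$. Any cluster point $\psi$ of the states $\omega_n(v_n^*\cdot v_n)$ is invariant, and $b=X^*g(e)X$ satisfies $\psi(b)\geq\frac34$.
\end{proof}

\section{Ideals in crossed products}

Throughout this section, $\alpha$ is a residually free flow on a separable nuclear \ca\ $A$, and $\gamma$ is a flow on a separable \ca\ $D$. We first show that an ideal of $(A\otimes D)\rtimes\R$ is induced as soon as it is invariant under one of the groups appearing in Theorem~\ref{thm:res}. We then use Theorem~\ref{thm:states} to produce such ideals.

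\begin{nota}
Let $\rho=(\pi,U)$ be a covariant representation of $A\otimes D$. We denote by $\pi_A$ and $\pi_D$ the associated commuting representations of $A$ and $D$ on the essential subspace. For $(t,p)\in\R^2$, set
\[\rho^{t,p}=\big(\pi\circ(\alpha_t\otimes\id_D),\ (e^{ipr}U_r)_{r\in\R}\big).\]
We call $\rho$ \emph{weakly regular} if $\rho^{0,p}\prec\rho$ for all $p$. The direct integral of the representations $\rho^{0,p}$ is the regular representation $\Ind(\pi)$. Hence $\rho$ is weakly regular if and only if $\Ind(\pi)\prec\rho$, that is, if and only if its kernel in the crossed product is induced.
\end{nota}

We recall what residual freeness says about single automorphisms. Let $\mathfrak p\in\Prim(A)$, and let $t\neq0$ satisfy $\alpha_t(\mathfrak p)=\mathfrak p$. All ideals of $(A/\mathfrak p)\rtimes_{\alpha_t}\Z$ are induced, so $\alpha_t$ is properly outer on $A/\mathfrak p$ by \cite[Theorem~10.4]{OP}. Given countably many such $t$, the following facts are standard consequences; see \cite{Kis81}, \cite[Sections~6 and~7]{OP} and \cite{KM}.
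\begin{itemize}
\item[(K1)] Given finitely many of the $t$ and finitely many $a\in A/\mathfrak p$, every nonzero hereditary subalgebra of $A/\mathfrak p$ contains a positive element $e$ of norm one for which all the norms $\|ea\alpha_t(e)\|$ are as small as we wish.
\item[(K2)] There is a faithful irreducible representation of $A/\mathfrak p$ which is inequivalent to its composition with each $\alpha_t$.
\end{itemize}

\begin{lma}\label{lma:vertical}
Let $p_0\neq0$. If $\rho^{0,p}\prec\rho$ for all $p\in p_0\Z$, then $\rho$ is weakly regular.
\end{lma}
\begin{proof}
Set $G=\frac{2\pi}{p_0}\Z$. Since $A$ is nuclear, every primitive ideal of $A\otimes D$ is the kernel of a tensor product of irreducible representations. By (K2), we can choose the first factor so that its translates under $G$ are pairwise inequivalent. Thus $G$ acts topologically freely on every invariant quotient of $A\otimes D$, and by \cite[Theorem~1]{AS} all ideals of $(A\otimes D)\rtimes G$ are induced. In particular, $\Ind_{\{0\}}^G(\pi)\prec\rho|_G$. Inducing to $\R$, we get
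\[\Ind(\pi)\prec\Ind_G^\R(\rho|_G)\cong\bigoplus_{p\in p_0\Z}\rho^{0,p}\prec\rho.\qedhere\]
\end{proof}

\begin{lma}\label{lma:centre}
Suppose that $\rho$ acts on a separable Hilbert space, that the centre $Z$ of $\pi_A(A)''$ is nontrivial, and that the flow on $Z$ is ergodic. Then $\rho$ is weakly regular.
\end{lma}
\begin{proof}
Note that $Z$ commutes with the range of $\pi$. If the flow on $Z$ is periodic, then $Z$ contains a unitary of some frequency $p_0\neq0$. Hence $\rho^{0,p_0}\cong\rho$, and Lemma~\ref{lma:vertical} applies.

Otherwise, $Z$ is realized by a free Borel flow with a quasi-invariant probability measure. Such a flow has cross sections with arbitrarily large gaps \cite{Wag}. Translating the section, we may arrange that the points within a prescribed time of it have small measure. Let $\ell$ be the time elapsed since the last visit to the section. The functions $e^{\pm ip\ell}$ provide, for each $p$, unitaries $u_n\in Z$ with $U_tu_nU_t^*-e^{ipt}u_n\to0$ strongly for all $t$. The matrix coefficients of the vectors $u_n\xi$ then show that $\rho^{0,p}\prec\rho$.
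\end{proof}

\begin{prop}\label{prop:lattice}
Let $\Sigma\subseteq\R^2$ be a lattice. If $\rho^{t,p}\prec\rho$ for all $(t,p)\in\Sigma$, then $\rho$ is weakly regular.
\end{prop}
\begin{proof}
It suffices to show that, for irreducible $\rho$, the direct sum $\rho^\Sigma=\bigoplus_{(t,p)\in\Sigma}\rho^{t,p}$ weakly contains $\Ind(\pi)$. By Lemma~\ref{lma:centre}, we may assume that $\pi_A(A)''$ is a factor. The kernel of $\pi_A$ is then an invariant primitive ideal, and we may assume that it is zero. Set
\[\Sigma^\perp=\{(\kappa,\tau)\in\R^2\colon\kappa t+\tau p\in2\pi\Z\text{ for all }(t,p)\in\Sigma\}.\]

Fix a pure state $\chi$ of $A$. We claim that there are smooth contractive columns $x_n$ over $A$ such that $\pi_A(x_n^*x_n)\to1$ strongly, and
\begin{equation}\label{eq:kish}
\|x_n^*ax_n-\chi(a)x_n^*x_n\|\to0\qquad\text{and}\qquad\|x_n^*a\alpha_\tau(x_n)\|\to0
\end{equation}
for all $a\in A$ and all $(\kappa,\tau)\in\Sigma^\perp$ with $\tau\neq0$. Indeed, use excision \cite{AAP} to find a nonzero hereditary subalgebra on which finitely many $a$ are compressed approximately to $\chi(a)$. Take $e$ in it as in (K1), and set $e_0=(e-1+\ep)_+$. Since $\pi_A(e_0)$ has central support $1$, there is a contractive column $x$ with entries in $e_0A$ such that $\pi_A(x^*x)$ is strongly close to $1$. As $\|ex-x\|\leq\ep$, smooth approximants of such columns prove the claim.

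Fix a vector $\xi$ and real functions $f,w\in C_c^\infty(\R)$ with $w\geq0$ and $w(0)>0$. For $x=x_n$, set
\[x_{t,p}=\int f(s-t)e^{ips}\alpha_s(x)\,ds\qquad\text{and}\qquad\eta=\big(w(t)^{1/2}\pi_A(x_{t,p})\xi\big)_{(t,p)\in\Sigma}.\]
We regard $\eta$ as a vector in a multiple of $\rho^\Sigma$. Let $a\in A$ be smooth, let $d\in D$, and let $r\in\R$. The matrix coefficient of $\eta$ at $(a\otimes d)\lambda_r$ is $\langle\pi_A(Y)\pi_D(d)U_r\xi,\xi\rangle$, where $Y=\sum_{(t,p)\in\Sigma}F(t,p)$ and
\[F(t,p)=w(t)\iint f(s-t)f(s-t+\tau-r)e^{ip\tau}\alpha_s(x)^*\alpha_t(a)\alpha_{s+\tau}(x)\,d\tau\,ds.\]
This is an $A$-valued Schwartz function. By Poisson summation, $Y$ is a fixed positive multiple of the sum, over $(\kappa,\tau)\in\Sigma^\perp$, of the terms
\[\int e^{-i\kappa s}\alpha_s\Big(x^*\Big[\int e^{i\kappa u}w(s-u)f(u)f(u+\tau-r)\alpha_{-u}(a)\,du\Big]\alpha_\tau(x)\Big)ds.\]
The bracket does not depend on $x$. It is $O((1+|\kappa|)^{-2})$, and it vanishes unless $s$ and $\tau-r$ lie in a fixed compact set. Hence we may let $n\to\infty$ term by term. The same bound with $a=1$ shows that the vectors $\eta$ remain bounded.

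By \eqref{eq:kish}, the terms with $\tau\neq0$ tend to zero, and $\pi_A(Y)$ converges strongly to a fixed positive multiple of
\[\Big(\sum_{(\kappa,0)\in\Sigma^\perp}\int w(t)e^{-i\kappa t}dt\Big)\int f(u)f(u-r)\chi(\alpha_{-u}(a))\,du.\]
The first factor is positive: it is either $\int w$, or a positive multiple of the sum of $w$ over a lattice in $\R$. The second factor is the matrix coefficient of $f\otimes\xi_\chi$ in $\Ind(\pi_\chi)$. Letting $f$ and $\xi$ vary, we conclude that $\rho^\Sigma$ weakly contains
\[\Ind(\pi_\chi)\otimes(\pi_D,U)\cong\Ind(\pi_\chi\otimes\pi_D).\]
Since $\chi$ is arbitrary and $A$ is nuclear, it follows that $\Ind(\pi)\prec\rho^\Sigma$.
\end{proof}

The following is the main technical result of the paper.

\begin{thm}\label{thm:standard}
Let $\sigma$ be a flow on a von Neumann algebra $M$ with separable predual, acting in standard form. Let $\pi_A\colon A\to M$ be an equivariant homomorphism with weakly dense range. Then the associated covariant representation $\rho$ of $A\otimes JM^cJ$ is weakly regular.
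\end{thm}
\begin{proof}
It is enough to consider separable invariant subalgebras $D\subseteq JM^cJ$. Disintegrating over the invariant part of the centre, we may assume that the flow on the centre of $M$ is ergodic. By Lemma~\ref{lma:centre}, we may then assume that $M$ is a factor.

\textbf{Claim:} \emph{if $a\in A$ and $d\in D$ are positive, with $\pi_A(a)\neq0$ and $d\neq0$, then some weakly regular $\rho_1\prec\rho$ does not vanish on $a\otimes d$.}

The claim implies the theorem. Indeed, the direct sum of these representations is weakly regular and weakly contained in $\rho$. By Kirchberg's slice lemma \cite[Lemma~4.1.9]{Ror}, it is faithful on $\pi_A(A)\otimes D$. It therefore weakly contains $\Ind(\pi)$, where $\rho=(\pi,U)$.

We prove the claim. Since $M$ is a factor, there is $z\in M^c$ such that $e=\pi_A(a)zJdJ$ is nonzero. Replace $M$ by $M\otimes\B(\ell^2)$ and $\pi_A$ by $\pi_A\otimes1$. This replaces $\rho$ by a multiple. Set $\cA=M^c$ and $\cD=J\cA J$, and take $k$, $\psi$ and $b$ from Theorem~\ref{thm:states}.

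We give $\cA\otimes_{\max}\cD$ the flow implemented by $U'_t=e^{it(T+k-JkJ)}$, which is the canonical implementation of $\sigma^k$. Covariant representations for this flow and for the unperturbed one correspond to each other by a bounded change of the generator. This correspondence respects weak containment and multiplication by characters. It also respects translation in the first tensor factor, up to unitary equivalence. Every such representation thus restricts to a covariant representation of $(A\otimes D,\alpha\otimes\gamma)$, compatibly with all three operations. For an invariant state $\omega$ on $\cA\otimes_{\max}\cD$, let $\rho_\omega$ denote its covariant GNS representation.

Approximating $\psi$ by normal states and averaging over long intervals, we find normal states $\psi_i$ converging to $\psi$ on $\cA$, with $\|\psi_i\circ\sigma^k_t-\psi_i\|\to0$ locally uniformly. The vectors $\xi_{\psi_i}$ are asymptotically $U'$-invariant. A cluster point $\omega$ of their vector states on $\cA\otimes_{\max}\cD$ is invariant, and $\rho_\omega$ is weakly contained in the representation on the standard Hilbert space. Moreover,
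\[\omega(x\otimes1)=\psi(x)=\omega(1\otimes Jx^*J)\quad\text{for all }x\in\cA.\]

Let $q$ be the support of $\psi$ in $\pi_\psi(\cA)''$, and set $N=q\pi_\psi(\cA)''q$. The flow $\sigma^k$ induces a flow on $N$, which we denote by $\varsigma$, and $\psi$ induces a faithful invariant normal state $\varphi$. The algebra $N$ is equivariantly anti-isomorphic to $\pi_\psi(\cA)'$, so $\varsigma$ is ergodic by extremality of $\psi$. We are thus in the setting of Section~1.

For $y\in\cD$, there is a normal functional $\omega_y$ on $N$ such that $\omega(x\otimes y)=\omega_y(q\pi_\psi(x)q)$ for all $x\in\cA$. Given $\Phi\in\cS_p$, set
\[\omega_\Phi(x\otimes y)=\omega_y\big(\Phi(q\pi_\psi(x)q)\big).\]
By the Kaplansky density theorem, the columns defining $\Phi$ can be approximated strongly by contractive columns over $\pi_\psi(\cA)$. Apply these to the cyclic vector of $\rho_\omega$. We obtain approximate eigenvectors of frequency $p$, whose states converge to $\omega_\Phi$. Hence $\omega_\Phi$ is an invariant state with the same marginals as $\omega$, and
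\begin{equation}\label{eq:contain}
(\rho_{\omega_\Phi})^{0,p}\prec\rho_\omega.
\end{equation}

Suppose that $N=\C$. Then $\omega$ is a product state, so the restriction $\rho_1$ of $\rho_\omega$ to $A\otimes D$ is a tensor product of covariant representations of $A$ and of $D$. The first of these is weakly regular, because all ideals of $A\rtimes_\alpha\R$ are induced. Hence so is $\rho_1$.

Suppose instead that $N\neq\C$. Take $E$ and $\Sigma$ from Theorem~\ref{thm:res}, and let $\rho_1$ be the restriction of $\rho_{\omega_E}$ to $A\otimes D$. Then $\rho_1\prec\rho$ by \eqref{eq:contain}. For $(t,p)\in\Sigma$, apply \eqref{eq:contain} with $\omega_E$ in place of $\omega$ and with $\Phi=\varsigma_t\circ E$. Since
\[(\omega_E)_\Phi=\omega_{E\circ\Phi}=\omega_E\circ(\sigma^k_t\otimes\id_{\cD}),\]
we get $\rho_1^{t,p}\prec\rho_1$. By Lemma~\ref{lma:vertical} or Proposition~\ref{prop:lattice}, $\rho_1$ is weakly regular.

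In both cases, the state defining $\rho_1$ has value at least $\frac34$ on each of the commuting positive contractions $b\otimes1$ and $1\otimes JbJ$. Its value on $b\otimes JbJ$ is therefore at least $\frac12$. This element belongs to the ideal generated by $\pi_A(a)\otimes d$, so $\rho_1$ does not vanish on $a\otimes d$. This proves the claim, and with it the theorem.
\end{proof}

\section{The Rokhlin property and classification}

In this section we turn Theorem~\ref{thm:standard} into a statement about central sequences, and prove Theorems~A and~B. We write $F_{\infty,\alpha}(A)$ for the continuous part of the central sequence algebra of $A$, modulo the annihilator of $A$. Recall from \cite{Kis96,Sza} that $\alpha$ has the \emph{Rokhlin property} if, for every $p\in\R$, this algebra contains a unitary of frequency $p$.

\begin{prop}\label{prop:central}
Let $\alpha$ be a residually free flow on a separable nuclear \ca\ $A$. Let $p\in\R$, let $F\subseteq A$ be finite, and let $\ep>0$. Then there is a contractive column $x$ over $A$ with $\|\delta(x)-ipx\|\leq\ep$, and with
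\[\|ax-xa\|\leq\ep\quad\text{and}\quad\|(1-x^*x)a\|\leq\ep\quad\text{for all }a\in F.\]
\end{prop}
\begin{proof}
Let $\mathcal X$ be the set of contractive columns with $\|\delta(x)-ipx\|\leq\ep$. It is closed under $\alpha$ and under convex combinations. The map
\[Y(x)=\sum_{a\in F}\big(a^*(1-x^*x)a+(ax-xa)^*(ax-xa)\big)\in A_+\]
respects convex combinations, and we need to make $\|Y(x)\|$ small.

Choose $\tau>0$ so small that $\alpha_s$ hardly moves $F$ for $0\leq s\leq\tau$. Taking convex combinations of the columns $\alpha_s(x)$, we see that it suffices to make the average of $\alpha_s(Y(x))$ over $[0,\tau]$ arbitrarily small. By the Hahn--Banach theorem, it is enough to show that $\inf_{x\in\mathcal X}\omega_\tau(Y(x))=0$ for every state $\omega$, where $\omega_\tau$ is the average of $\omega\circ\alpha_s$ over $[0,\tau]$.

Let $M$ be the weak closure of $A$ in $\Ind(\pi_\omega)$. Then $\omega_\tau$ is normal on $M$, and $\alpha$ extends to a flow $\sigma$ on $M$. Put $M$ in standard form, fix a cyclic and separating unit vector $\xi$, and set $D=JM^cJ$. By Theorem~\ref{thm:standard}, we have $\rho^{0,p}\prec\rho$. Hence there are unit vectors $\eta_i\in H^{\oplus\infty}$ with
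\begin{equation}\label{eq:approx}
\langle abU_t\eta_i,\eta_i\rangle\to e^{ipt}\langle abU_t\xi,\xi\rangle\qquad(a\in A+\C1,\ b\in D),
\end{equation}
locally uniformly in $t$. In particular, the maps $t\mapsto U_t\eta_i$ are asymptotically equicontinuous. Replacing $b\in M'$ by its average over a short time interval, we deduce that $\langle b\eta_i,\eta_i\rangle\to\langle b\xi,\xi\rangle$ for all $b\in M'$. By Lemma~\ref{lma:columns}, we may assume that there are contractive columns $x_i$ over $M$ with $\|x_i\xi-\eta_i\|\to0$. Note that $x_i^*x_i\to1$ strongly.

Let $a\in A+\C1$ and $t\in\R$, and choose $b\in D$ with $b\xi$ close to $aU_t\xi$. By \eqref{eq:approx}, the norm of $e^{-ipt}aU_t\eta_i-b\eta_i$ converges to that of $aU_t\xi-b\xi$. For large $i$, we therefore have
\[x_iaU_t\xi\approx x_ib\xi=bx_i\xi\approx b\eta_i\approx e^{-ipt}aU_t\eta_i\approx e^{-ipt}aU_tx_i\xi.\]
Thus $(ax_i-x_ia)\xi\to0$ for $a\in A$, and $(\sigma_t(x_i)-e^{ipt}x_i)\xi\to0$ locally uniformly in $t$.

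Let $f\in C_c^\infty(\R)$ be a probability density with $\|f'\|_1\leq\ep$, and set $x_i'=\int f(t)e^{-ipt}\sigma_t(x_i)\,dt$. Then $x_i'-x_i\to0$ strongly, and so $\omega_\tau(Y(x_i'))\to0$. By the Kaplansky density theorem, each $x_i'$ is a strong limit of columns $\int f(t)e^{-ipt}\alpha_t(x)\,dt$, with $x$ a contractive column over $A$. These belong to $\mathcal X$, which finishes the proof.
\end{proof}

\begin{thm}\label{thm:main}
Let $\alpha$ be a flow on a separable nuclear \ca\ $A$. Then the following are equivalent:
\begin{enumerate}
\item $\alpha$ is residually free;
\item for every flow $\gamma$ on a \ca\ $D$, all ideals of $(A\otimes D)\rtimes_{\alpha\otimes\gamma}\R$ are induced;
\item $\alpha\otimes\id_{\OI}$ has the Rokhlin property.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (1), and set $\beta=\alpha\otimes\id_{\OI}$. Fix $n\in\mathbb{N}$. For $|j|\leq n^2$, use Proposition~\ref{prop:central} to choose a column $(x_{j,l})_l$ for the frequency $j/n$. Choose approximately central isometries $t_{j,l}\in\OI$ with pairwise orthogonal ranges, and set $s_{n,j}=\sum_lx_{j,l}\otimes t_{j,l}$. We let the finite sets increase with $n$ to dense subsets, and take all tolerances to be at most $2^{-n}$.

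Normalize the Fourier transform so that it is unitary and turns translation by $t$ into multiplication by $e^{ipt}$. For $\zeta\in L^2(\R)$ with $\hat\zeta\in C_c(\R)$, the sequence
\[\mathfrak s_n(\zeta)=n^{-1/2}\sum_{|j|\leq n^2}\hat\zeta(j/n)s_{n,j}\]
defines an element $\mathfrak s(\zeta)$ of $F_{\infty,\beta}(A\otimes\OI)$. The map $\mathfrak s$ is linear and equivariant, and Riemann sums show that $\mathfrak s(\zeta')^*\mathfrak s(\zeta)=\langle\zeta,\zeta'\rangle1$. It therefore extends to $L^2(\R)$, so $\beta$ is isometrically shift-absorbing. For flows on $\OI$-absorbing \ca s, this is equivalent to the Rokhlin property; see \cite[Section~6]{GS}. Hence (3) holds.

Assume (3). Conjugation by a sequence representing a Rokhlin unitary of frequency $p$ converges pointwise to the corresponding dual automorphism of $(A\otimes\OI\otimes D)\rtimes\R$. All ideals of this algebra are thus invariant under the dual flow, and hence induced. Since $\OI$ is simple and nuclear, (2) follows.

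Finally, assume (2), and let $G\subseteq\R$ be a closed subgroup. Take $D=C_0(\R/G)$. By Green's imprimitivity theorem \cite{Gre}, the crossed product in (2) is Morita equivalent to $A\rtimes_\alpha G$, and induced ideals correspond to induced ideals. This gives (1).
\end{proof}

\begin{cor}\label{cor:class}
Let $\alpha$ and $\beta$ be residually free flows on separable nuclear \ca s $A$ and $B$.
\begin{enumerate}
\item The flows $\alpha\otimes\id_{\mathcal{O}_2\otimes\K}$ and $\beta\otimes\id_{\mathcal{O}_2\otimes\K}$ are cocycle conjugate if and only if there is an equivariant homeomorphism $\Prim(A)\cong\Prim(B)$.
\item The flows $\alpha\otimes\id_{\OI\otimes\K}$ and $\beta\otimes\id_{\OI\otimes\K}$ are cocycle conjugate if and only if there is such a homeomorphism with respect to which $A$ and $B$ are equivalent in ideal-related $KK$-theory.
\end{enumerate}
\end{cor}
\begin{proof}
The conditions are clearly necessary. Conversely, by Kirchberg's classification theorems \cite{Gab20,Gab24}, the homeomorphism is induced by an isomorphism of the stabilized algebras. We thus obtain two flows on one separable, nuclear, $\OI$-absorbing \ca, which induce the same flow on its primitive ideal space. Both have the Rokhlin property by Theorem~\ref{thm:main}, and so they are cocycle conjugate by \cite[Theorem~B]{Sza}.
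\end{proof}

We close by noting that both kinds of subgroup are needed in the definition of residual freeness.

\begin{eg}
On $\bigotimes_{n\in\mathbb{N}}M_3$, consider the product flow given by $\mathrm{diag}(0,1,\sqrt2)$ in each factor. All nonzero times are outer, so the crossed products by cyclic subgroups are simple. On the other hand, the product ground state yields a covariant representation with positive generator, which is not weakly regular.
\end{eg}

\begin{eg}
Let $\theta$ be irrational, and let $u$ and $v$ generate the rotation algebra, with $vuv^*=e^{2\pi i\theta}u$. Set $\alpha_t(u)=e^{2\pi it}u$ and $\alpha_t(v)=e^{2\pi it/\theta}v$. The crossed product by $\R$ is a twisted group algebra of $\Z^2\times\R$ with nondegenerate commutation bicharacter, so it is simple \cite{Gre}. However, $\alpha_\theta=\Ad(v)$, so $\alpha$ is not residually free.
\end{eg}

\end{document}
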